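# A boundary exchange principle for spectral interpolation: no well-conditioned Padua points in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Padua points allow interpolation of total degree $n$ on the square with a bounded condition number in the Chebyshev basis. We prove that the cube of dimension $d\ge3$ has no such nodes. For all nodes and all weights, the condition number is at least $c(\log n)^{1/(d+3)}$. It remains unbounded under oversampling by a factor $1+o(1)$. The proof shows that the exchange of opposite boundary frequencies, known from Lissajous nodes, is forced by stability alone. As an application, we prove that a convex polytope with a Riesz basis of exponentials is centrally symmetric and has centrally symmetric facets. This determines all such polytopes in dimension three, and all rational ones in every dimension.

## 1. Introduction

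In spectral methods, a function is recovered from samples by solving a linear system for its expansion coefficients. One would like to use no more samples than coefficients and still have a well-conditioned system. On the square, the Padua points achieve this [3]. They are generated by a Lissajous curve, and it is a long-standing problem to find nodes of the same quality on the cube; see [2, 4].

Let $\Pi_n^d$ be the space of polynomials of total degree at most $n$, and let $\|\cdot\|$ be the $L^2$ norm of the product Chebyshev measure on $[-1,1]^d$. The *condition number* $\kappa_n(\mathcal X)$ of a finite set $\mathcal X\subset[-1,1]^d$ is the infimum of all $\kappa$ for which there are weights $w_x\ge0$ with

$$\|P\|^2\le\sum_{x\in\mathcal X}w_x|P(x)|^2\le\kappa^2\|P\|^2,\qquad P\in\Pi_n^d. \tag{1}$$

This is the spectral condition number of the Chebyshev–Vandermonde matrix after the best scaling of its rows. For the Padua points it is at most $\sqrt2$.

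The goal of this article is to settle the problem, in this $L^2$ form, in the negative. Theorem 5 shows that for $d\ge3$ every set of $\dim\Pi_n^d$ nodes satisfies $\kappa_n(\mathcal X)\ge c_d(\log n)^{1/(d+3)}$. The Lissajous–Chebyshev nodes of [6] do not contradict this, since for $d\ge3$ they belong to other polynomial spaces.

In Erb's analysis of spherical Lissajous nodes [7], discrete orthogonality identifies two boundary parts of the spectral index set, and either one may be discarded. We show that every stable node set permits such an exchange, up to a small error in dimension. The logarithmic growth of polyhedral Dirichlet kernels, which also appears in [7], lets us carry out the exchange after moving only some of the facets. Comparing dimensions then gives a geometric condition, which fails for the spectrum of total degree.

The same argument applies to exponential bases. A convex polytope has a Riesz basis of exponentials if it and all its faces are centrally symmetric, by a theorem of Debernardi and Lev [5]. For *orthogonal* bases, symmetry of the polytope and of its facets is necessary [9, 13]. This belongs to the theory of Hadwiger invariants [15], which also underlies our Proposition 1.

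Much less is known about necessity for Riesz bases. The first set without such a basis was found by Kozma, Nitzan and Olevskii [14]. Ortega-Cerdà [16] has excluded balls and triangles. The device of comparing slightly translated spectra comes from this line of work, and we do not claim the necessity of central symmetry as new. The relation between polynomial sampling and band-limited functions is studied by Huang [12]. The new point here is an obstruction at faces of codimension two. To our knowledge, Theorem 7 gives the first centrally symmetric polytopes without a Riesz basis, among them the octahedron.

Section 2 contains the geometry and Section 3 the orthogonality estimates. We prove the exchange principle in Section 4, and apply it to the cube in Section 5 and to Riesz bases in Section 6.

## 2. Spectral polytopes

Let $d\ge2$ and let
$$\Omega=\{\xi\in\mathbb R^d:\ \nu_F\cdot\xi\le c_F\ \text{for all facets }F\}$$
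be a convex polytope with nonempty interior and outer unit normals $\nu_F$. We call $\Omega$ *balanced* if $\Omega$ and all its facets are centrally symmetric. A polytope is *admissible* if it arises from $\Omega$ by changing each $c_F$ by at most $1$. All admissible polytopes lie in a ball $\{|\xi|\le M\}$. In Sections 2–4, the constants $c,C$ and those implied by $\lesssim$ depend only on $\Omega$ and may change from line to line.

Given orthonormal vectors $\nu,u$, we divide the facets into three classes:

- $\mathcal F_1$: the facets with $\nu_F=\pm\nu$;
- $\mathcal F_2$: the other facets with $\nu_F\in\operatorname{span}\{\nu,u\}$;
- $\mathcal F_3$: the facets with $\nu_F\notin\operatorname{span}\{\nu,u\}$.

Three normals taken from the three different classes are linearly independent. We write $\Omega(\alpha_1,\alpha_2,\alpha_3)$ for the polytope obtained by translating the half-spaces of $\mathcal F_i$ by $\alpha_i\in\mathbb R^d$. Thus $\Omega(\theta,\theta,\theta)=\Omega+\theta$, and adding a multiple of $u$ to $\alpha_1$ has no effect. For small $\delta>0$ we set

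$$S_0=\Omega(0,\delta u,0),\qquad S_1=\Omega(\delta^2\nu,\delta u,0). \tag{2}$$

**Proposition 1.** *If $\Omega$ is not balanced, then $\nu,u$ can be chosen such that $|\operatorname{vol}S_1-\operatorname{vol}S_0|\ge c\delta^3$ for all sufficiently small $\delta$.*

*Proof.* We use Minkowski's theorem that a convex polytope is determined up to translation by the normals and volumes of its facets [17]. In particular, it is centrally symmetric if opposite facets always have equal volume. A missing facet counts as having volume zero.

Let $F_\pm$ be the facets of $\Omega$ with normals $\pm\nu$, and let $F_\pm(\delta)$ be the corresponding facets of $S_0$. No constraint from $\mathcal F_2\cup\mathcal F_3$ has normal $\pm\nu$. Hence the sections $\{\nu\cdot\xi=t\}$ cut out by these constraints have volumes that are Lipschitz in $t$ and $\delta$ near $F_\pm$. It follows that $|F_\pm(\delta)|=|F_\pm|+O(\delta)$ and

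$$\operatorname{vol}S_1-\operatorname{vol}S_0=\delta^2\big(|F_+(\delta)|-|F_-(\delta)|\big)+O(\delta^4). \tag{3}$$

If $\Omega$ is not centrally symmetric, we choose $\nu$ with $|F_+|\ne|F_-|$ and any unit vector $u\perp\nu$. The claim then follows from (3).

Otherwise $d\ge3$, and some facet $F_+$ is not centrally symmetric. Let $\nu$ be its normal. For a unit vector $u\perp\nu$, let $v(u)$ be the $(d-2)$-volume of the face of $F_+$ with outer normal $u$. By Minkowski's theorem we can choose $u$ with $v(u)\ne v(-u)$.

In the hyperplane of $F_+$, the constraints from $\mathcal F_2$ define a slab $l\le u\cdot\xi\le m$, possibly with infinite endpoints. Passing to $F_+(\delta)$ moves this slab by $\delta$. No constraint from $\mathcal F_3$ has normal $\pm u$ within the hyperplane. So the sections $\{u\cdot\xi=t\}$ cut out by $\mathcal F_3$ have a Lipschitz volume $s(t)$ near $F_+$.

We have $s(m)=v(u)$. This is clear if $F_+$ reaches the level $m$, and otherwise both sides vanish by the continuity of $s$. Likewise $s(l)=v(-u)$. Therefore
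$$|F_+(\delta)|=|F_+|+\delta\big(v(u)-v(-u)\big)+O(\delta^2).$$
Since $F_-$ is a translate of $-F_+$, the same formula holds for $F_-$ with $v(u)$ and $v(-u)$ interchanged. Now (3) gives
$$\operatorname{vol}S_1-\operatorname{vol}S_0=2\delta^3\big(v(u)-v(-u)\big)+O(\delta^4).\qquad\square$$

**Example 1.** The spectrum of total degree is the cross-polytope $\{|\xi_1|+\dots+|\xi_d|\le1\}$. For $d=2$ it is a square and is balanced. For $d\ge3$ its facets are simplices of dimension at least two, so it is not balanced.

## 3. Approximate orthogonality structure of boundary layers

Fix a cubic grid of mesh size $h\le1$, and let $Q$ be a cube of large side length $r$ that is a union of grid cells. A *cell projection* $A$ is determined by a family of cells: $Af$ equals the mean of $f$ on each of these cells and vanishes elsewhere.

We identify $Q$ with a torus. For a bounded set $S\subset\mathbb R^d$, let $P_S$ be the orthogonal projection of $L^2(Q)$ onto
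$$\operatorname{span}\{e^{i\xi\cdot x}:\ \xi\in S\cap(2\pi/r)\mathbb Z^d\}.$$
The projection of $L^2(\mathbb R^d)$ onto the functions with spectrum in $S$ is denoted by $p_S$. The Fourier multiplier with symbol $m$ is denoted by $m(D)$. For operators, $\|\cdot\|$ is the operator norm. We put
$$\|T\|_2=r^{-d/2}\|T\|_{\mathrm{HS}},\qquad \delta=r^{-1/8}.$$

**Proposition 2.** *For every admissible $S$ there is a function $m_S:\mathbb R^d\to[0,1]$ that is the Fourier transform of a measure of total variation at most $(\log r)^C$ and satisfies $\|P_S-m_S(D)\|_2\lesssim\delta^2$. Moreover,*
$$\|P_S-1_Q\,p_S\,1_Q\|_2\lesssim\delta^2. \tag{4}$$

*Proof.* Write $S=\{\xi:\nu_F\cdot\xi\in I_F\text{ for all }F\}$ with intervals $I_F$ of bounded length. Let $R=\sqrt r=\delta^{-4}$. Fix a Schwartz function $w\ge0$ on $\mathbb R$ with integral $1$ whose Fourier transform is supported in $[-1,1]$. We define
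$$m_S(\xi)=\prod_F\big(1_{I_F}*Rw(R\,\cdot)\big)(\nu_F\cdot\xi).$$
Each factor is the Fourier transform of a measure on the line $\mathbb R\nu_F$ with density $\lesssim\min\{1,|s|^{-1}\}1_{\{|s|\le R\}}$. So $m_S$ is the Fourier transform of a measure of total variation at most $(\log r)^C$, supported in a ball of radius $CR$.

The difference $m_S-1_S$ is $O((1+Rt)^{-2})$ at distance $t$ from the hyperplanes bounding the slabs $\{\nu_F\cdot\xi\in I_F\}$. Outside a fixed ball it is $O((R|\xi|)^{-d})$. Within that ball, a slab of width $t\ge1/r$ contains $O(tr^d)$ points of $(2\pi/r)\mathbb Z^d$. Hence
$$\int_{\mathbb R^d}|m_S-1_S|^2+r^{-d}\sum_{\xi\in(2\pi/r)\mathbb Z^d}|m_S(\xi)-1_S(\xi)|^2\lesssim R^{-1}=\delta^4 .$$
This proves the first estimate. It also shows that $p_S$ may be replaced by $m_S(D)$ on $\mathbb R^d$ in (4).

The convolution kernel of $m_S(D)$ has $L^2$ norm $O(1)$. The kernels on the torus and on $\mathbb R^d$ agree at $(x,y)\in Q\times Q$ unless $x$ lies within distance $CR$ of $\partial Q$. Their difference therefore has squared norm $\|\cdot\|_2^2\lesssim R/r=\delta^4$. $\square$

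A *layer with normal $\nu_F$ and width $t$* is an operator $P_S-P_{S'}$, where $S,S'$ are admissible and differ only in the number $c_F$, by at most $t$. The next result holds for every cell projection.

**Proposition 3.** *Let $T$ be a product of at most $L$ factors, each of which is $A$, a projection $P_S$ with $S$ admissible, or a layer. Suppose that $j\ge1$ of the factors are layers with linearly independent normals and widths $t_1,\dots,t_j\in[\delta^2,1]$. Then*
$$\|T\|_2\le(\log r)^{CL}\big(\sqrt{t_1\cdots t_j}+\delta^2\big).$$

*Proof.* Let $\nu_1,\dots,\nu_j$ be the normals of these layers. The symbol of the $i$-th layer is supported in a slab $|\nu_i\cdot\xi-c_i|\le t_i$. Complete the normals to a basis $\nu_1,\dots,\nu_d$ by coordinate vectors, and put $t_i=M$ and $c_i=0$ for $i>j$.

Fix $\varphi\in C_c^\infty(\mathbb R)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. Set $\varphi_i(\xi)=\varphi((\nu_i\cdot\xi-c_i)/t_i)$. For $i\le j$ we insert $\varphi_i(D)$ next to the $i$-th layer, and for $i>j$ we insert it next to the first. This does not change $T$.

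Now replace every $P_S$, including those inside the layers, by $m_S(D)$, and call the result $T'$. All factors have norm at most $1$, so Proposition 2 gives $\|T-T'\|_2\lesssim L\delta^2$.

Every factor of $T'$ is dominated pointwise by convolution with a positive measure:

- for $A$, the measure has density $h^{-d}1_{[-h,h]^d}$ and mass $2^d$;
- for $m_S(D)$ and the smoothed layers, it has mass at most $(\log r)^C$;
- for $\varphi_i(D)$, it lives on $\mathbb R\nu_i$ and has density $Ct_i(1+t_i|s|)^{-2}$.

Convolutions commute. Hence the kernel of $T'$ is bounded by the periodization of $(\mu*g)(x-y)$, where $\mu$ has mass at most $(\log r)^{CL}$ and
$$g(s_1\nu_1+\dots+s_d\nu_d)=\prod_{i=1}^d t_i(1+t_i|s_i|)^{-2}.$$
The periodization of $g$ has $L^1$ norm $O(1)$. Since $t_ir\ge1$ for all $i$, its supremum is $O(t_1\cdots t_j)$. Its $L^2$ norm is therefore $O(\sqrt{t_1\cdots t_j})$, and Young's inequality completes the proof. $\square$

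## 4. Exchange of boundary layers

We can now prove our main technical result. It says that the Fourier projection of an unbalanced polytope cannot stay at distance less than one from a cell projection on large cubes.

**Theorem 4.** *Let $\Omega$ be a convex polytope that is not balanced. There are $c,r_0>0$, depending only on $\Omega$, with the following property. Suppose that $r\ge r_0$, that $0<\gamma\le\frac12$, and that a cell projection $A$ on $L^2(Q)$ satisfies*
$$1_Q\,p_\Omega\,1_Q-A=X+K,\qquad\|X\|\le1-\gamma,\qquad\|K\|_2\le r^{-1/4}. \tag{5}$$
*Then*
$$\frac1\gamma\log\frac1\gamma\ \ge\ c\,\frac{\log r}{\log\log r}.$$

*Proof.* We may assume $\gamma\ge1/\log r$. Put
$$\rho=1-\frac\gamma2,\qquad k=\Big\lceil\frac{20}\gamma\log\frac1\gamma\Big\rceil,\qquad\tau=\frac1{100k}.$$
Then $\rho^{2k}\le e^{-\gamma k}\le\tau$. We take $\nu,u$ from Proposition 1 and $S_0,S_1$ from (2).

*Step 1: Translated spectra.* Conjugation by $e^{i\theta\cdot x}$ turns $p_\Omega$ into $p_{\Omega+\theta}$. It changes $A$ by $O(|\theta|)$ in operator norm, because $e^{i\theta\cdot x}$ varies by $O(|\theta|)$ on each cell. Since $\delta$ is much smaller than $\gamma$, (4) and (5) give, for $|\theta|\le2\delta$,
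$$P_{\Omega+\theta}-A=X_\theta+K_\theta,\qquad\|X_\theta\|\le\rho,\qquad\|K_\theta\|_2\lesssim\delta^2. \tag{6}$$

*Step 2: Negligible operators.* We call $T$ *negligible* if $\|T\|_2\le(\log r)^{Ck}\delta^2$, and we write $T\equiv T'$ if $T-T'$ is negligible. Sums of $C^k$ negligible operators are negligible. So are products of a negligible operator with operators of norm at most $C^k$.

We call $T$ *$t$-small* if it is the sum of an operator of norm at most $t$ and an operator of rank at most $(\log r)^{Ck}\delta^4r^d$. An operator $T$ has at most $r^d\|T\|_2^2/t^2$ singular values above $t$. Hence a negligible operator is $\tau^2$-small, and in particular $\tau$-small.

Define
$$P_*=P_{S_0\cap S_1},\qquad a=P_{S_0}-P_*,\qquad b=P_{S_1}-P_*,\qquad D_s=P_{S_s}-A\quad(s=0,1).$$
The projections $a$ and $b$ are zero or layers with normal $\mp\nu$ and width $\delta^2$. Let $q\in\{a,b\}$. By Proposition 3, a product of $O(k)$ factors of the type considered there is negligible in each of these cases:

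(i) it contains $q$ and a layer of width $\delta^2$ from $\mathcal F_2\cup\mathcal F_3$;

(ii) it contains $q$, a layer of width $\delta$ from $\mathcal F_2$, and a layer of width $\delta$ from $\mathcal F_3$.

Indeed, in both cases the normals are independent and the product of the widths is $\delta^4$.

*Step 3: The operator $qD_s^{2k}$ is $5\tau$-small for $s=0,1$.* Put $\sigma=s\delta^2\nu$ and
$$G=P_{\Omega(\sigma,0,0)}-A,\qquad B_2=P_{\Omega(\sigma,\delta u,0)}-P_{\Omega(\sigma,0,0)},\qquad B_3=P_{\Omega(\sigma,\delta u,\delta u)}-P_{\Omega(\sigma,\delta u,0)}.$$
Then $D_s=G+B_2$. Moving one facet at a time, we see that $B_i$ is a sum of boundedly many layers of width $\delta$ from $\mathcal F_i$.

In the same way, $G$ differs from $P_{\Omega+\sigma}-A$ by boundedly many layers of width $\delta^2$ from $\mathcal F_2\cup\mathcal F_3$. The same holds for $G+B_2+B_3$ and $P_{\Omega+\sigma+\delta u}-A$. We expand the powers and use (i) and (6) to obtain
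$$qG^{2k}\equiv qX_\sigma^{2k},\qquad q(G+B_2+B_3)^{2k}\equiv qX_{\sigma+\delta u}^{2k}. \tag{7}$$
Both right-hand sides have norm at most $\tau$. In particular, $qG^{2k}$ is $2\tau$-small.

For $i=2,3$ let $U_i=q\big((G+B_i)^{2k}-G^{2k}\big)$. Every term in the expansion of $U_i$ contains $q$ and $B_i$. Hence $U_2U_3^*\equiv0$ by (ii). Also by (ii), the terms of $q(G+B_2+B_3)^{2k}$ that contain both $B_2$ and $B_3$ are negligible. Together with (7), this gives
$$U_2+U_3\equiv N:=q\big(X_{\sigma+\delta u}^{2k}-X_\sigma^{2k}\big),\qquad\|N\|\le2\tau .$$
Multiplying by the adjoint, we find
$$U_2U_2^*\le U_2U_2^*+U_3U_3^*=NN^*+K'$$
with a negligible self-adjoint operator $K'$.

The operator $K'$ has at most $(\log r)^{Ck}\delta^4r^d$ eigenvalues above $\tau^2$. If $f$ is orthogonal to the corresponding eigenvectors, then $\|U_2^*f\|^2\le5\tau^2\|f\|^2$. Thus $U_2$ is $3\tau$-small. Since $qD_s^{2k}=qG^{2k}+U_2$, the claim follows.

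*Step 4: The exchange.* We use the classical algebra of two projections (see [1]). We have $\|D_s\|\le1$, the operator $D_s^2$ commutes with $P_{S_s}$ and $A$, and
$$P_{S_s}AP_{S_s}=(1-D_s^2)P_{S_s},\qquad AP_{S_s}A=(1-D_s^2)A .$$
Therefore $Z_s=P_{S_s}\sum_{j=0}^{k-1}D_s^{2j}A$ satisfies
$$\|Z_s\|\le k,\qquad Z_sP_{S_s}=(1-D_s^{2k})P_{S_s},\qquad AZ_s=A(1-D_s^{2k}).$$
These relations give
$$Z_0Z_1=Z_0(1-D_1^{2k}),\qquad aZ_0a=a-aD_0^{2k}a,\qquad aZ_0P_*=-aD_0^{2k}P_* .$$
Since $Z_1=P_*Z_1+bZ_1$, we arrive at
$$aZ_0\,b\,Z_1a=a-aD_0^{2k}a-aZ_0D_1^{2k}a+aD_0^{2k}P_*Z_1a. \tag{8}$$

By Step 3, the last three terms of (8) add up to a $\frac12$-small operator, because $5\tau(1+2k)<\frac12$. The left-hand side has rank at most $\operatorname{rank}b$. An operator at distance less than $1$ from the projection $a$ is injective on the range of $a$. Hence
$$\operatorname{rank}a\le\operatorname{rank}b+(\log r)^{Ck}\delta^4r^d .$$
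Interchanging $(S_0,a)$ and $(S_1,b)$ gives the same inequality with $a$ and $b$ interchanged.

*Step 5: Counting.* Counting lattice points, we have
$$\operatorname{rank}b-\operatorname{rank}a=\Big(\frac r{2\pi}\Big)^d(\operatorname{vol}S_1-\operatorname{vol}S_0)+O(r^{d-1}).$$
Since $r^{-1}=\delta^8$, Proposition 1 and Step 4 yield $c\delta^3\le(\log r)^{Ck}\delta^4$. This means $r^{1/8}\lesssim(\log r)^{Ck}$, so $k\ge c\log r/\log\log r$. $\square$

**Remark 1.** The operator $bZ_1a$ plays the role of the aliasing map between the two boundary parts of the spectral set in [7]. The polytopes $S_0$ and $S_1$ are not translates of $\Omega$, and need not be stably sampled. Step 3 shows that this failure is almost invisible from the layers $a$ and $b$.

## 5. Numerical condition of interpolation on the cube

We now state our main result. It covers interpolation, where $\varepsilon=0$, as well as weighted least squares with slight oversampling.

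**Theorem 5.** *Let $d\ge3$, $n\ge2$ and $0\le\varepsilon\le\frac12$. Every set $\mathcal X\subset[-1,1]^d$ with $\#\mathcal X\le(1+\varepsilon)\dim\Pi_n^d$ satisfies*
$$\kappa_n(\mathcal X)\ge c_d\big(\log\min\{n,1/\varepsilon\}\big)^{1/(d+3)},$$
*where $1/0=\infty$ and $c_d>0$ depends only on $d$.*

*Proof.* Let $\Omega$ be the cross-polytope and $T=\min\{n,1/\varepsilon\}$. Suppose that (1) holds. Since $\kappa\ge1$, we may assume that $T$ is large.

We substitute $\cos(x_i/n)$ for the $i$-th variable. Then $\Pi_n^d$ becomes
$$V=\operatorname{span}\Big\{\prod_i\cos(k_ix_i/n):\ k\in\mathbb N_0^d,\ k_1+\dots+k_d\le n\Big\}\subset L^2([0,\pi n]^d).$$
After rescaling the weights, (1) holds for $f\in V$ with Lebesgue measure and with nodes $\lambda\in[0,\pi n]^d$. Let $p$ be the orthogonal projection onto $V$, and $p(x,y)$ its kernel.

*Step 1: A cell projection.* The cosine expansion of the kernel gives $p(y,y)\lesssim1$ and $|\nabla_xp(x,y)|\lesssim1$. Keeping only the terms with all $k_i\le n/d$ and using $\cos^2t+\cos^22t\ge\frac7{16}$, we also get $p(y,y)\ge c$. Apply (1) to $f=p(\cdot,y)$. This shows that the nodes in a ball of a fixed small radius, and hence those in any unit cube, have total weight $O(\kappa^2)$.

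The even periodic extension of $f\in V$ has frequencies in $\Omega$. So Sobolev's and Bernstein's inequalities give
$$\sum_J\sup_{J^*}|\nabla f|^2\lesssim\|f\|^2, \tag{9}$$
where $J$ runs through the unit grid cubes meeting $[0,\pi n]^d$ and $J^*$ is the threefold enlargement of $J$.

Divide $[0,\pi n]^d$ into cells of side $h\asymp c_1/\kappa$, with a small constant $c_1$. Assign to each node $\lambda$ a cell containing it, and let $f_\lambda$ be the mean of $f$ on that cell. By (9),
$$\sum_\lambda w_\lambda|f(\lambda)-f_\lambda|^2\le Ch^2\kappa^2\|f\|^2\le\tfrac14\|f\|^2 .$$
Hence $\sum_\lambda w_\lambda|f_\lambda|^2\ge\frac14\|f\|^2$. Let $A$ be the cell projection of the assigned cells. Each cell carries weight $O(\kappa^2)$, so
$$\|Af\|^2\ge ch^d\kappa^{-2}\|f\|^2\ge c\kappa^{-d-2}\|f\|^2,\qquad f\in V .$$

Let $A_0$ be the orthogonal projection onto $AV$. It has the same finite rank as $p$, and $A_0f=Af$ for $f\in V$. Therefore
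$$\|p-A_0\|=\|(1-A_0)p\|\le1-\gamma,\qquad\gamma=c\kappa^{-d-2}. \tag{10}$$
The projection $A_1=A-A_0$ has rank at most $\#\mathcal X-\dim V\lesssim\varepsilon n^d$.

*Step 2: Localization.* Let $r$ be the largest multiple of $h$ with $r\le T^{1/(d+3)}$. The cube $[\pi n/4,3\pi n/4]^d$ contains at least $c(n/r)^d$ disjoint cubes of side $r$ that are unions of cells. For one of them, say $Q$, we have
$$\|1_QA_11_Q\|_2^2\lesssim\varepsilon\le1/r. \tag{11}$$

With $\sigma$ running through the sign changes of the coordinates,
$$p(x,y)=(2\pi n)^{-d}\sum_\sigma\ \sum_{k\in n\Omega\cap\mathbb Z^d}e^{ik\cdot(x-\sigma y)/n}.$$
Let $x,y\in Q$. The term $\sigma=\mathrm{id}$ is a Riemann sum for the kernel of $p_\Omega$, with error $O(r/n)$. For every other $\sigma$, some coordinate of $(x-\sigma y)/n$ lies in $[\pi/2,3\pi/2]$. The geometric sums in that coordinate are bounded, so the term is $O(1/n)$. Thus
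$$\|1_Q(p_\Omega-p)1_Q\|_2^2\lesssim r^{d+2}/n^2\le1/r. \tag{12}$$

By (10)–(12), condition (5) holds for large $r$ with
$$X=1_Q(p-A_0)1_Q,\qquad K=1_Q(p_\Omega-p-A_1)1_Q .$$
The cross-polytope is not balanced, so Theorem 4 gives
$$\kappa^{d+2}\log(C\kappa)\ge c\,\frac{\log T}{\log\log T}.$$
This implies the assertion. $\square$

A positive cubature formula of degree $2n$ satisfies (1) with $\kappa=1$. We therefore obtain the following consequence.

**Corollary 6.** *For $d\ge3$ there is an $\varepsilon_d>0$ such that, for all large $n$, every positive cubature formula of degree $2n$ for the product Chebyshev measure has more than $(1+\varepsilon_d)\dim\Pi_n^d$ nodes.*

**Remark 2.** Together with the Chebyshev and Padua points, Theorem 5 shows that total degree interpolation on $[-1,1]^d$ can be uniformly well conditioned exactly when $d\le2$. We do not claim that the exponent $1/(d+3)$ is sharp. The theorem concerns the $L^2$ condition number and does not determine the smallest Lebesgue constant in the uniform norm.

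## 6. Application to Riesz bases of exponentials

As a final application, we let the cube $Q$ in Theorem 4 grow while $\gamma$ stays fixed.

**Theorem 7.** *Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a convex polytope with nonempty interior. If $L^2(\Omega)$ has a Riesz basis $\{e^{i\lambda\cdot\xi}\}_{\lambda\in\Lambda}$ with $\Lambda\subset\mathbb R^d$, then $\Omega$ and all its facets are centrally symmetric.*

*Proof.* The hypothesis means that $f\mapsto(f(\lambda))_{\lambda\in\Lambda}$ is an isomorphism from the range of $p_\Omega$ onto $\ell^2(\Lambda)$. In particular, $\Lambda$ is separated. Take a grid of mesh size $h$ so fine that the points of $\Lambda$ lie in distinct cells, and let $f_\lambda$ be the mean of $f$ on the cell of $\lambda$.

Inequality (9) also holds on $\mathbb R^d$ for functions with spectrum in $\Omega$. Hence the maps $f\mapsto(f(\lambda))$ and $f\mapsto(f_\lambda)$ differ by $O(h)$ in norm. For small $h$, the second map is therefore an isomorphism too.

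Thus the cell projection $A$ of these cells maps the range of $p_\Omega$ isomorphically onto the range of $A$. Its adjoint is also an isomorphism, and so
$$\|p_\Omega-A\|=\max\{\|(1-A)p_\Omega\|,\ \|(1-p_\Omega)A\|\}<1 .$$
Condition (5) now holds with $K=0$ and a fixed $\gamma>0$ on arbitrarily large cubes $Q$. By Theorem 4, $\Omega$ is balanced. $\square$

For the converse we use three published results:

- A convex polytope has a Riesz basis of exponentials if it and its faces of all dimensions are centrally symmetric [5].
- A balanced polytope with rational vertices multi-tiles $\mathbb R^d$ by a lattice [8].
- A bounded Riemann measurable set that multi-tiles by a lattice has a Riesz basis of exponentials [10]; see also [11].

In dimension three, the faces of a balanced polytope below the facets are segments and points, so the first result applies. Combining these results with Theorem 7 gives the classification.

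**Corollary 8.** *Let $\Omega\subset\mathbb R^d$ be a convex polytope with nonempty interior. Suppose that $d=3$, or that $d\ge2$ and $\Omega$ has rational vertices. Then $L^2(\Omega)$ has a Riesz basis of exponentials if and only if $\Omega$ and all its facets are centrally symmetric. In particular, the cross-polytope has such a basis only for $d\le2$.*

**Remark 3.** For $d\ge4$, we do not decide the case of a balanced polytope that has no rational affine image and has a lower-dimensional face without a centre of symmetry.

## References

1. J. Avron, R. Seiler and B. Simon. The index of a pair of projections. *J. Funct. Anal.* 120 (1994), 220–237.
2. L. Białas-Cież, S. De Marchi and M. Suder. Geometric properties of the Lebesgue function. arXiv:2605.23299 (2026).
3. L. Bos, M. Caliari, S. De Marchi, M. Vianello and Y. Xu. Bivariate Lagrange interpolation at the Padua points: the generating curve approach. *J. Approx. Theory* 143 (2006), 15–25.
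4. L. Bos, S. De Marchi and M. Vianello. Trivariate polynomial approximation on Lissajous curves. *IMA J. Numer. Anal.* 37 (2017), 519–541.
5. A. Debernardi and N. Lev. Riesz bases of exponentials for convex polytopes with symmetric faces. *J. Eur. Math. Soc.* 24 (2022), 3017–3029.
6. P. Dencker and W. Erb. Multivariate polynomial interpolation on Lissajous–Chebyshev nodes. *J. Approx. Theory* 219 (2017), 15–45.
7. W. Erb. A spectral interpolation scheme on the unit sphere based on the nodes of spherical Lissajous curves. arXiv:1802.06546 (2018).
8. N. Gravin, S. Robins and D. Shiryaev. Translational tilings by a polytope, with multiplicity. *Combinatorica* 32 (2012), 629–649.
9. R. Greenfeld and N. Lev. Fuglede's spectral set conjecture for convex polytopes. *Anal. PDE* 10 (2017), 1497–1538.
10. S. Grepstad and N. Lev. Multi-tiling and Riesz bases. *Adv. Math.* 252 (2014), 1–6.
11. M. N. Kolountzakis. Multiple lattice tiles and Riesz bases of exponentials. *Proc. Amer. Math. Soc.* 143 (2015), 741–747.
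12. X. Huang. Polynomial spaces are locally Paley–Wiener: spectral geometry and sampling redundancy. arXiv:2611.25844 (2026).
13. M. N. Kolountzakis. Non-symmetric convex domains have no basis of exponentials. *Illinois J. Math.* 44 (2000), 542–550.
14. G. Kozma, S. Nitzan and A. Olevskii. A set with no Riesz basis of exponentials. *Rev. Mat. Iberoam.* 39 (2023), 2007–2016.
15. N. Lev and B. Liu. Spectrality of polytopes and equidecomposability by translations. *Int. Math. Res. Not.* (2021), 13867–13891.
16. J. Ortega-Cerdà. There are no Riesz bases of exponentials in balls and triangles. Preprint (2026). Cited from memory; not used in the proofs.
17. R. Schneider. *Convex Bodies: The Brunn–Minkowski Theory*, second edition. Cambridge University Press, 2014.
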